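\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remn}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[The embedding problem for 2-spheres is undecidable]
{The embedding problem for 2-spheres\\ in simply connected 4-manifolds is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

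\begin{abstract}
No algorithm decides whether a map $f\colon S^2\to X^4$ is homotopic to a
topologically flat embedding, even when $X$ is one fixed compact, simply
connected 4-manifold with boundary. In fact, for every recursively enumerable
set $E$ of integers there are such a manifold and classes $\xi,\zeta\in\pi_2X$
for which $\xi+n\zeta$ is represented by a flat sphere exactly when $n\in E$.
The invariants $\lambda$ and $\mu$ of Wall and the invariant $\tau$ of
Schneiderman and Teichner vanish on all of these classes.

The same manifolds show that the topological minimal genus function of a simply
connected 4-manifold need not be computable. The embeddings come from Freedman's
theory for polycyclic groups. The obstruction comes from commutator relations in
the infinite cyclic cover of the complement, which are made to encode a system
of Diophantine equations.
\end{abstract}

\maketitle

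\section{Introduction}

For $n>2$, a single computation settles whether an $n$-sphere in a
$2n$-manifold can be moved to an embedding: one checks whether Wall's
self-intersection number $\mu$ vanishes \cite{W}. Kervaire and Milnor \cite{KM}
showed that this is false for $n=2$. In \cite{ST1}, Schneiderman and Teichner
started an obstruction theory for the problem of deciding whether
$f\colon S^2\to X^4$ is homotopic to a flat embedding when no dual sphere is
available. They found a secondary invariant $\tau(f)$, and their theory of
Whitney towers \cite{ST2} continues to all orders.

The problem has been solved in several settings, always by conditions that are
explicit. With a dual sphere and a good fundamental group, only $\mu$ and the
Kervaire--Milnor invariant matter \cite{FQ}; see \cite{KPRT} for other surfaces.
For closed simply connected manifolds, Lee and Wilczy\'nski \cite{LW1,LW2} and
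Hambleton and Kreck \cite{HK} determined the classes represented by spheres
whose complement has abelian fundamental group. The same has been done for knot
traces \cite{FMNOPR}. One may hope that, at least for simply connected $X$, a
longer list of such conditions gives the general answer.

In this paper we show that there is no such list. Recall that a set of integers
is \emph{recursively enumerable} if some algorithm lists its elements.

\begin{thm}\label{main}
Let $E\subset\Z$ be recursively enumerable and let $g\geq 0$. There are a
compact, smooth, simply connected spin $4$-manifold $X$ with trivial
intersection form, and classes $\xi,\zeta\in H_2X=\pi_2X$, with the following
properties.
\begin{enumerate}
\item If $n\in E$, then $\xi+n\zeta$ is represented by a flat embedded sphere
whose complement has polycyclic fundamental group.
\item If $n\notin E$, then $\xi+n\zeta$ is not represented by a flat embedded
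sphere. It is not even represented by a flat surface of genus $g_1$ in
$X\mathbin{\#}g_2(S^2\times S^2)$ with $g_1+g_2\leq g$.
\end{enumerate}
\end{thm}

The manifold $X$ is obtained by attaching $0$-framed $2$-handles to the
$4$-ball, and $\xi,\zeta$ are the classes of two of these handles. Taking for
$E$ a set that is not recursive gives the following.

\begin{cor}\label{cor}
There is a compact, smooth, simply connected $4$-manifold $X$ for which no
algorithm decides whether a given element of $\pi_2X$ is represented by a flat
embedding. For any given $g$ one can also arrange that no computable function on
$H_2X$ stays within $g/2$ of the topological minimal genus function.
\end{cor}

More is true for this $X$: the classes that do not embed are not recursively
enumerable. So even an infinite, effectively given sequence of computable
obstructions must vanish on some sphere that cannot be embedded.

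\begin{remn}\label{rem:invariants}
Let $f$ represent $\xi+n\zeta$, for any $n$. Then $\mu(f)=0$, and
$\lambda(f,A)=0$ for all $A\in\pi_2X$. Also $\tau(f)=0\in\Z/2$, because $f$ is
homotopic to a smooth embedding after adding a fixed number of copies of
$S^2\times S^2$; see Remark~\ref{rem:stable}.
\end{remn}

Undecidability in dimension four is usually inherited from the fundamental
group. This is so for Markov's theorem on the homeomorphism problem, and for the
theorem of Kastenholz and Pedron \cite{KP} on the genus of singular surfaces in
$2$-complexes. Here $\pi_1X$ is trivial, and we use Hilbert's tenth problem
instead, as was done for the extension problem in homotopy theory in
\cite{CKMVW}. The closest precursor that we know of is
\cite[Section~8]{ST3}, where quadratic Diophantine equations appear in the
indeterminacy of the invariant for pulling apart four spheres. That invariant
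rests on the lower central series of the complement, which gives no information
for a single sphere in a simply connected manifold.

The idea of the proof is as follows. The exterior $W$ of a sphere in the class
$\xi+n\zeta$ has $H_1W=\Z$. Let $t$ generate the deck group of its infinite
cyclic cover $\wt W$. A commutator relation in $\pi_1\wt W$ must come from
$H_2\wt W$. That group cannot be controlled, since the sphere may be knotted in
any way. However, the relations on which $t$ acts unipotently are controlled by
$H_2W$, and hence by $X$. We design $\partial X$ so that three things happen.
\begin{itemize}
\item Blanchfield duality forces certain classes $a,c,c'$ to be independent in
$H_1(\wt W;\R)$. Other curves $x_1,x_2,x_3$ are forced only to be multiples
$y_ia$ of $a$. The numbers $y_i$ depend on the embedding.
\item Signatures force the relation $[x_2,c][x_3,c']=1$.
\item The only relation that $H_2X$ provides between these classes is
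$[a,c][x_1,c']=1$.
\end{itemize}
Then the forced relation is an integer multiple of the one provided, which says
that $y_2$ is an integer and that $y_3=y_1y_2$. Any Diophantine system can be
assembled from such equations. Conversely, a solution tells us how to build $W$.

Several of the tools are well known. Forcing a curve to die by tying in a knot
whose signature exceeds a Cheeger--Gromov bound is the method of Cochran, Orr and
Teichner \cite{COT,CT}; we use its extension to groups with torsion by Cha and
Orr \cite{CO}. That such a knot does no harm when the curve is null-homotopic is
an idea from \cite{CFT}. The link between $H_2$ and commutators goes back to
Hopf and Stallings \cite{St}.

\begin{remn}
The disc embedding theorem is applied only for polycyclic and trivial groups.
Theorem~\ref{main} is therefore independent of the recently announced failure
of that theorem for free groups \cite{O}. Part (ii) applies in particular to
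smooth surfaces, but the spheres in part (i) are only known to be flat. We do not
settle the smooth embedding problem, nor the case of closed manifolds.
\end{remn}

The obstruction is set up in Section~\ref{sec:R}, the manifold $X$ is built in
Section~\ref{sec:X}, and the two parts of Theorem~\ref{main} are proved in
Sections~\ref{sec:yes} and~\ref{sec:no}. All manifolds are compact and oriented.
A flat surface is a locally flat, closed, connected surface in the interior of a
$4$-manifold. We use normal bundles for flat surfaces as provided by
\cite[Section~9.3]{FQ}.

\section{Preliminaries}\label{sec:prelim}

We write $\Lambda=\Z[t^{\pm1}]$, $\Lambda_\Q=\Q[t^{\pm1}]$,
$\Lambda_\R=\R[t^{\pm1}]$ and $\K=\R(t)$. The $0$-surgery on a knot $J$ is
$M_J$. Throughout, $\theta=(1+\sqrt5)/2$. The polynomial $t^2-t-1$ has the roots
$\theta$ and $-\theta^{-1}$, and $t^2+t-1$ has the roots $\theta^{-1}$ and
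$-\theta$.

We first put Diophantine sets into a convenient shape. A \emph{form} is an
expression
\[
\ell=\alpha+\alpha_0z+\alpha_1y_1+\dots+\alpha_ky_k
\]
with coefficients in $\Z[\theta]$. A \emph{system} is a finite set of equations
$\ell_1\cdot\ell_2=\ell_3$ between forms, where each $\ell_2$ has integer
coefficients and does not involve $z$. We require that the equations
$0\cdot y_i=0$, for $i=1,\dots,k$, belong to the system. They look superfluous,
but in Section~\ref{sec:no} they will force the $y_i$ to be integers.

\begin{lem}\label{lem:system}
For every recursively enumerable $E\subset\Z$ there is a system which has a
solution with $z=\theta^n$ and $y\in\Z^k$ if and only if $n\in E$.
\end{lem}

\begin{proof}
The set of $(y_1,y_2)\in\Z^2$ with $y_1\theta+y_2=\theta^n$ for some $n\in E$ is
recursively enumerable. By the theorem of Davis, Putnam, Robinson and
Matiyasevich \cite{D}, it is a projection of the set of integer zeros of an
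integer polynomial. Introduce a new unknown for each multiplication needed to
evaluate this polynomial. This gives equations $\ell_1\cdot\ell_2=\ell_3$ with
integer coefficients. Add the equations $0\cdot y_i=0$ and
$0\cdot0=z-\theta y_1-y_2$. The claim follows because the powers $\theta^n$ are
distinct elements of $\Z[\theta]$.
\end{proof}

Next we list the facts about von Neumann $\rho$-invariants that we need; see
\cite{COT,CO}. Let $p$ be a prime. Say that a countable group has \emph{type $p$}
if it has a finite subnormal series whose quotients are abelian and have no
torsion prime to $p$.

\begin{itemize}
\item[(R1)] If $W$ is a topological $4$-manifold with a homomorphism
$\pi_1W\to\Gamma$, then $\rho(\partial W)=\sign^{(2)}_\Gamma W-\sign W$.

\item[(R2)] For each closed $3$-manifold $Y$ there is a constant $C(Y)$ with
$|\rho(Y,\psi)|\leq C(Y)$ for all homomorphisms $\psi$ defined on $\pi_1Y$
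\cite{CG}.

\item[(R3)] Let $\Gamma$ have type $p$, and let $C_*$ be a finitely generated
free chain complex over $\Z\Gamma$. If $H_i(\Z/p\otimes_{\Z\Gamma}C_*)=0$ for
$i\leq1$, then $H_i(\NN\Gamma\otimes_{\Z\Gamma}C_*)$ has $L^2$-dimension zero for
$i\leq1$ \cite[Theorem~6.6 and Lemma~6.8]{CO}.

\item[(R4)] If $\psi$ is defined on $\pi_1M_J$ and has cyclic image, then
$\rho(M_J,\psi)$ is the average of the Levine--Tristram signature of $J$ over the
characters of this cyclic group \cite[Section~8]{CO}.
\end{itemize}

We apply (R4) to a connected sum $J$ of $d$ trefoils of the same handedness,
chosen so that the signature is $2d$ on the open arc from $e^{\pi i/3}$ through
$-1$ to $e^{5\pi i/3}$. It is $0$ on the complementary open arc. At least half of
the $p^i$-th roots of unity lie on the first arc when $i\geq1$. Hence
\begin{equation}\label{eq:trefoil}
\rho(M_J,\psi)\geq d\quad\text{if the image of $\psi$ is $\Z$ or $\Z/p^i$ with
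$i\geq1$,}
\end{equation}
while $\rho(M_J,\psi)=0$ for trivial $\psi$.

From Freedman's theory we use the classification of closed simply connected
$4$-manifolds, the simply connected $h$-cobordism theorem, and the
\emph{hyperbolic embedding theorem} \cite{FQ}, \cite[Section~2.1]{PRT}. The last
one says the following. Suppose that $\pi_1W$ is good, for example polycyclic,
and that $2r$ classes in $\pi_2W$ form a hyperbolic basis for $\lambda$ and have
vanishing reduced self-intersection numbers. Then $W$ is homeomorphic to a
connected sum $W'\mathbin{\#}r(S^2\times S^2)$.

The next lemma is a special case of a theorem of Boyer \cite{B}.

\begin{lem}\label{lem:unique}
Let $X$ and $X'$ be simply connected spin topological $4$-manifolds with trivial
intersection forms. Suppose that they have the same connected boundary $Y$ and
induce the same spin structure on it. Then they are homeomorphic relative to $Y$.
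\end{lem}

\begin{proof}
The inclusions give $H_2X\cong H_2Y\cong H_2X'\cong\Z^b$. The closed manifold
$Z=X\cup(Y\times I)\cup-X'$ is simply connected and spin. There is an exact
sequence $0\to H_2X\to H_2Z\to H_2(X',Y)\to0$, so $H_2Y$ is a Lagrangian summand
of $H_2Z$. Extend a basis of it to a hyperbolic basis. Freedman's classification
then identifies $Z$ with the boundary of $\natural_b\,S^2\times D^3$ in such a
way that $H_2Y$ maps isomorphically to the second homology of this $5$-manifold.
The $5$-manifold is thus a simply connected $h$-cobordism from $X$ to $X'$
relative to $Y\times I$, and hence a product.
\end{proof}

\section{The module $\RR$}\label{sec:R}

In this section $W$ is a connected manifold with $H_1W=\Z$, with infinite cyclic
cover $\wt W$. Put $G=\pi_1W$, so that $G'=[G,G]=\pi_1\wt W$. The deck
transformation $t$ acts on $H_1\wt W$ by conjugation. In the exact sequence
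\[
H_2\wt W\xrightarrow{t-1}H_2\wt W\longrightarrow H_2W\longrightarrow
H_1\wt W\xrightarrow{t-1}H_1\wt W\longrightarrow0
\]
the last map $t-1$ is a surjective endomorphism of a Noetherian module, hence an
isomorphism. Therefore $A:=H_1(\wt W;\R)$ has finite dimension, and
\begin{equation}\label{eq:milnor}
H_2W=H_2\wt W/(t-1)H_2\wt W.
\end{equation}

Let $h\colon G'\to A$ be the Hurewicz map. Let $A^+$ and $A^-$ be the generalized
eigenspaces of $t$ for the eigenvalues $\theta$ and $\theta^{-1}$, and write
$u^\pm$ for the components of $u\in A$ in them. On
\[
\LL:=A^+\otimes_\R A^-
\]
the diagonal action of $t$ is \emph{unipotent}. For $u,v\in A$ put
\[
u\wedge v:=u^+\otimes v^--v^+\otimes u^-\in\LL.
\]

\begin{defi}
The \emph{area} is the homomorphism of $\Lambda$-modules
$\area\colon H_2\wt W\to\LL$ obtained by composing the map to
$H_2(A;\Z)=\bigwedge^2_\Z A$ induced by $h$ with $\wedge$. Its image is denoted
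by $\RR$.
\end{defi}

Thus a closed surface in $\wt W$ with a symplectic basis of curves $u_i,v_i$ has
area $\sum_ih(u_i)\wedge h(v_i)$. We stress that $\RR$ is a module over
$\Z[t^{\pm1}]$ and not a vector space. It is through this that integers will
appear. The first lemma bounds $\RR$ from above.

\begin{lem}\label{lem:upper}
If classes in $H_2\wt W$ project to generators of $H_2W$, then their areas
generate $\RR$ over $\Lambda$.
\end{lem}

\begin{proof}
Let $\RR'$ be the submodule that they generate. By \eqref{eq:milnor} we have
$\RR=\RR'+(t-1)\RR$. Iterate this, and use that $t-1$ is nilpotent on $\LL$.
\end{proof}

To bound $\RR$ from below we need relations that hold in suitable quotients
of~$G$.

\begin{defi}
A quotient $\Gamma$ of $G$ is \emph{admissible} if $H_1\Gamma=\Z$, the commutator
subgroup $\Gamma'$ is nilpotent, and $\Gamma$ has type $p$ for some prime $p$. An
element of $G'$ is \emph{hidden} if it is trivial in every admissible quotient.
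\end{defi}

\begin{lem}\label{lem:lower}
If $x\in G'$ is hidden, then $h(x)=0$. If moreover $x=\prod_i[u_i,v_i]$ with
$u_i,v_i\in G'$, then $\sum_ih(u_i)\wedge h(v_i)\in\RR$.
\end{lem}

\begin{proof}
Let $p$ be a prime and let $\chi\colon\LL\to\Q_p/\Z_p$ be an additive map that
vanishes on $\RR$. Define a central extension $H=A\times\Q_p/\Z_p$ of $A$ by
\[
(u,\sigma)(v,\sigma')=\bigl(u+v,\ \sigma+\sigma'+\chi(u^+\otimes v^-)\bigr).
\]
The commutator of these two elements is $(0,\chi(u\wedge v))$. Since $\Q_p/\Z_p$
is divisible, $H^2(\wt W;\Q_p/\Z_p)=\Hom(H_2\wt W,\Q_p/\Z_p)$. The class of the
extension pulls back to $\pm\chi\circ\area=0$ in this group. The map
$H^2(G';\Q_p/\Z_p)\to H^2(\wt W;\Q_p/\Z_p)$ is injective, so $h$ lifts to a
homomorphism $\tilde h\colon G'\to H$.

Let $\Gamma$ be the quotient of $G$ by the intersection of all conjugates of
$\ker\tilde h$. Then $\Gamma'$ embeds in a product of copies of $H$. It is
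therefore nilpotent, and it is an extension of a subgroup of $\prod A$ by a
subgroup of $\prod\Q_p/\Z_p$. Neither of these has torsion prime to $p$. So
$\Gamma$ is admissible and $\tilde h(x)=1$.

Taking $\chi=0$ gives $h(x)=0$. If $x=\prod_i[u_i,v_i]$, we find that every
$\chi$ as above vanishes on $\sum_ih(u_i)\wedge h(v_i)$. Such maps separate the
points of $\LL/\RR$, because maps to $\Q/\Z=\bigoplus_p\Q_p/\Z_p$ separate the
points of any abelian group.
\end{proof}

\section{The manifold $X$}\label{sec:X}

Fix $g$, and fix a system for $E$ as in Lemma~\ref{lem:system}, with $k$
unknowns. We make $2g+1$ copies of the system, indexed by $j=0,\dots,2g$, and in
each copy we repeat every equation $N$ times, where
\[
q=1+(2g+1)k,\qquad N=q+6g+2.
\]
A \emph{cell} is a triple $\gamma=(j,\mathbf e,\nu)$, where $j$ is a copy,
$\mathbf e$ is an equation and $1\leq\nu\leq N$. The repetitions are there to
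absorb a bounded amount of homology that we cannot control.

\subsection*{A slice knot}
Consider the group
\[
\langle\,t,a\mid t^2at^{-2}=a\cdot tat^{-1}\,\rangle .
\]
It is the semidirect product of the free group on $a$ and $tat^{-1}$ with
$\langle t\rangle$, and its Alexander module is $\Lambda/(t^2-t-1)=\Z[\theta]$.
It is the group of a smooth slice disc in $B^4$, with meridian $t$, by the
following standard construction. Build a $4$-manifold with two $1$-handles and
one $2$-handle from the presentation. Setting $t=1$ turns the relation into
$a=1$. So, after crossing changes of the attaching circle, adding a $2$-handle
along $t$ gives $B^4$. The cocore of the added handle is the disc. Its exterior
has no $3$-handles, so the knot group maps onto the group above. Reversing the
orientation of the knot replaces $t$ by $t^{-1}$ and the Alexander module by
$\Lambda/(t^2+t-1)$.

Let $R$ be the connected sum of one copy of this knot for each $j$, with
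generator $a_j$, and of two copies of its reverse for each cell $\gamma$, with
generators $c_\gamma$ and $c'_\gamma$. The exterior $V$ of the resulting slice
disc has $\partial V=M_R$ and $\pi_1V=F\rtimes\langle t\rangle$, where $F$ is a
free group of finite rank. The kernel $P_0$ of the surjection
\[
H_1(M_R;\Lambda_\R)\longrightarrow H_1(V;\Lambda_\R)
\]
satisfies $P_0=P_0^\perp$ for the nonsingular Blanchfield form $\Bl$ of $R$
\cite[Theorem~4.4]{COT}. Choose a finite set $\mathcal K$ that normally generates
the kernel of the surjection $\pi_1(S^3\smallsetminus R)\to\pi_1V$. The classes
of its elements generate $P_0$. Lift the $a_j,c_\gamma,c'_\gamma$ and a basis of
$F$ to $\pi_1(S^3\smallsetminus R)$, keeping their names.

\subsection*{Relators and tests}
Let $L_0$ be the split union of $R$ and an unlink with $q$ components. Call the
meridians of the unlink $s$ and $x_{ji}$, for $0\leq j\leq2g$ and $1\leq i\leq k$.
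On $\pi=\pi_1(S^3\smallsetminus L_0)$ define
\[
\varphi_n\colon\pi\to\Z,\qquad t\mapsto1,\quad s\mapsto n,\quad x_{ji}\mapsto0,
\]
and let $\pi_*$ be the intersection of the kernels of all $\varphi_n$. For
$u\in\pi_*$ and $\alpha=\alpha'+\alpha''\theta\in\Z[\theta]$ write
$u^\alpha=u^{\alpha'}\cdot tu^{\alpha''}t^{-1}$. A form $\ell$ then gives the
words
\[
w_j(\ell)=a_j^{\,\alpha}\,(sa_js^{-1})^{\alpha_0}\,
x_{j1}^{\,\alpha_1}\cdots x_{jk}^{\,\alpha_k}\in\pi_*.
\]
For a cell $\gamma=(j,\mathbf e,\nu)$, where $\mathbf e$ is the equation
$\ell_1\cdot\ell_2=\ell_3$, put
\[
r_\gamma=[a_j,c_\gamma]\,[w_j(\ell_1),c'_\gamma],\qquad
v_\gamma=[w_j(\ell_2),c_\gamma]\,[w_j(\ell_3),c'_\gamma].
\]
The \emph{relators} are the $r_\gamma$ together with all the triple commutators
$[[f,f'],f'']$ of basis elements of $F$. Let $m$ be their number. The
\emph{tests} are the $v_\gamma$ together with the elements of $\mathcal K$.

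Each relator is written as a product of one or two commutators of elements of
$\pi_*$. Represent these elements by the circles of an embedded wedge in
$S^3\smallsetminus L_0$, with disjoint wedges for different relators. Thicken the
wedges to disjoint surfaces $S_1,\dots,S_m$ whose connected boundaries represent
the relators. Put $L_1=L_0\cup\partial S_1\cup\dots\cup\partial S_m$. This link
has
\[
b=1+q+m
\]
components, and all of its linking numbers vanish.

Lift the tests to the fundamental group of the complement of $L_0$ and the
$S_i$. For $v_\gamma$ we do this by lifting its four entries and forming the same
product of commutators. Represent the lifted tests by disjoint curves
$\eta_1,\dots,\eta_l$ in this complement. The $S_i$ are thin neighborhoods of
graphs, so by crossing changes in the complement we can make the $\eta_i$ an
unlink in $S^3$. Each $\eta_i$ has linking number zero with every component
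of~$L_1$.

\subsection*{Tying in a knot}
Let $M$ and $Y_0$ be the $0$-surgeries on $L_0$ and $L_1$. Thus
$M=M_R\mathbin{\#}q(S^1\times S^2)$. Choose an even integer
\begin{equation}\label{eq:d}
d>C(Y_0)+\max_\Sigma C(\Sigma\times S^1)+2(b+2g)+2l,
\end{equation}
where $\Sigma$ runs over the closed surfaces of genus at most $g$. Let $J$ be the
sum of $d$ trefoils as in \eqref{eq:trefoil}. Its Arf invariant is zero. Replace
a tubular neighborhood of each $\eta_i$ by the exterior of $J$, so that the
meridian of $J$ becomes the longitude of $\eta_i$ and the longitude of $J$
becomes the meridian of $\eta_i$. Since the $\eta_i$ form an unlink, this turns
$S^3$ into $S^3$, and it turns $L_1$ into a link $L$ with vanishing linking
numbers.

\begin{defi}
Let $X$ be the result of attaching $0$-framed $2$-handles to $B^4$ along $L$, and
let $Y=\partial X$. The classes $\xi$ and $\zeta$ are those of the handles on the
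components with meridians $t$ and $s$.
\end{defi}

The manifold $X$ is smooth, simply connected and spin, with $H_2X=\Z^b$ and
trivial intersection form. Note that it does not depend on $n$. Its boundary $Y$
is obtained from $Y_0$ by tying in $J$ along the $\eta_i$. Extend $\varphi_n$ to
$Y_0$ and $Y$ by sending the meridians of the $\partial S_i$ to $0$. Then the
values of $\varphi_n$ on the meridians of $L$ are the coefficients of
$\xi+n\zeta$. The surface $S_i$ caps off to a closed surface $T_i\subset Y$,
which represents the class of the handle on $\partial S_i$. The $T_i$ and the
copies of the exterior of $J$ all lift to the infinite cyclic cover given by
$\varphi_n$.

Let $Q$ be the complement in $M$ of thin neighborhoods of the $S_i$ and the
$\eta_i$. It is a subspace of each of $M$, $Y_0$ and $Y$, and we take base points
in it.

\begin{lem}\label{lem:Y}
Take coefficients twisted by $\varphi_n$.
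\begin{enumerate}
\item There is a homomorphism
$\iota\colon H_1(M;\Lambda_\R)\to H_1(Y;\Lambda_\R)$ that sends the class in $M$
of any cycle in $Q$ to its class in $Y$. On the summand $H_1(M_R;\Lambda_\R)$ it
takes $\Bl$ to the linking form of $Y$ with values in $\K/\Lambda_\R$.
\item $\dim_\K H_2(Y;\K)\geq b-1$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the infinite cyclic covers. By general position, every class in
$H_1(M;\Lambda_\R)$ is represented by a cycle in $Q$. Let $C$ be a $2$-chain in
$M$ whose boundary lies in $Q$. The $S_i$ lift and miss $\partial C$, so $C$
meets each lift of $\partial S_i$ algebraically zero times. Remove from $C$ the
meridian discs around these intersections, and join the resulting circles along
the boundary of a tubular neighborhood of the lift. Replace each meridian disc of
a lift of $\eta_i$ by a lifted Seifert surface for $J$. The result is a chain
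$C'$ in $Y$ with $\partial C'=\partial C$, and it has the same intersection
numbers as $C$ with all cycles in $Q$. This proves (i).

For (ii), apply the same construction to lifts of the $q$ spheres in the summands
$S^1\times S^2$ of $M$. The resulting $q$ cycles in $Y$ are dual to cycles in $Q$
representing $st^{-n}$ and the $x_{ji}$. These $1$-cycles miss the $T_i$, while
the $T_i$ are dual to the meridians of the $\partial S_i$. So we have $q+m$
classes in $H_2(Y;\K)$ whose matrix of intersection numbers with $q+m$ suitable
$1$-cycles is block triangular and invertible.
\end{proof}

\begin{remn}\label{rem:stable}
Since its Arf invariant vanishes, $J$ is obtained from the unknot by band passes,
that is, by $0$-surgeries on Hopf links whose components are null-homologous in
the exterior of the unknot. Hence, for some $r$, the manifold
$X\mathbin{\#}r(S^2\times S^2)$ arises from the $0$-trace of $L_1$ by adding
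$2$-handles along curves that have linking number zero with $L_1$. As $L_0$ is
smoothly slice, $\xi$ and $\zeta$ are represented there by disjoint smooth
spheres with trivial normal bundles. Tubing parallel copies together embeds every
class $\xi+n\zeta$. This justifies Remark~\ref{rem:invariants}.
\end{remn}

\section{Proof of Theorem~\ref{main}(i)}\label{sec:yes}

Let $n\in E$, and let $y\in\Z^k$ solve the system with $z=\theta^n$. We build the
exterior of the sphere first and recognize the ambient manifold afterwards.

Start with the boundary connected sum of $V$ and $q$ copies of $S^1\times B^3$.
Its boundary is $M$, and its fundamental group is the free product of $\pi_1V$
with the free group on $s$ and the $x_{ji}$. The $0$-trace of $L_0$ induces a spin
structure on $M$, which agrees with that of $S^3$ away from $L_0$. It extends
over our $4$-manifold, because that manifold is spin and restriction to $M$ is an
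isomorphism on $H^1(\,\cdot\,;\Z/2)$. Do surgery on $q$ interior circles
representing
\[
st^{-n}\qquad\text{and}\qquad x_{ji}\,a_j^{-y_i},
\]
with the framings for which the spin structure extends. Then attach $0$-framed
$2$-handles along the $\partial S_i$. The result is a spin manifold $W_0$ with
\[
\partial W_0=Y_0,\qquad\chi(W_0)=-q+2q+m=b-1.
\]
Its fundamental group $G$ is the quotient of $\pi_1V=F\rtimes\langle t\rangle$ by
the relators, in which $s$ is replaced by $t^n$ and $x_{ji}$ by $a_j^{y_i}$. The
triple commutators normally generate the third term $F_3$ of the lower central
series of $F$. So $G$ is polycyclic. It is normally generated by $t$, and the map
$H_1Y_0\to H_1W_0=\Z$ is $\varphi_n$.

We claim that every $\eta_i$ is null-homotopic in $W_0$. For the tests in
$\mathcal K$ this is clear. In the abelianization of $F$, the word $w_j(\ell)$
becomes $\ell(\theta^n,y)\cdot a_j$, an element of the summand
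$\Z[\theta]\cdot a_j$. In $F/F_3$ the commutator is bilinear and depends only on
classes in the abelianization. For an equation $\ell_1\cdot\ell_2=\ell_3$, the
value $\kappa=\ell_2(y)$ is an integer and
$\ell_3(\theta^n,y)=\kappa\,\ell_1(\theta^n,y)$. Hence
$v_\gamma=r_\gamma^{\,\kappa}$ in $F/F_3$, and $v_\gamma$ is trivial in $G$.

Since $J$ has Arf invariant zero, $M_J$ vanishes in
$\Omega_3^{\mathrm{Spin}}(S^1)\cong\Z/2$. After surgery on circles, it bounds a
spin manifold $Z$ whose fundamental group is infinite cyclic and generated by the
meridian. The intersection form of $Z$ is even and unimodular. By adding copies
of the $\pm E_8$ manifold and of $S^2\times S^2$ we make it hyperbolic, say of
rank $2r$. Then $\chi(Z)=2r$. All of $H_2Z$ is spherical, as $\pi_1Z=\Z$.

Glue $l$ copies of $Z$ to $W_0$, identifying a neighborhood of the meridian of
$J$ in $M_J$ with a neighborhood of $\eta_i$ in $Y_0$. The result $W_1$ has
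boundary $Y$ and fundamental group $G$. It is spin, since one of the two spin
structures on $Z$ matches along each solid torus. By the claim, each copy of
$\pi_1Z$ maps trivially to $G$. So the equivariant intersection numbers of
spheres in the copies of $Z$ are their ordinary intersection numbers, and their
reduced self-intersection numbers vanish. The hyperbolic embedding theorem gives
\[
W_1\cong W\mathbin{\#}lr(S^2\times S^2).
\]
Here $W$ is spin, $\partial W=Y$, $\pi_1W=G$ and $\chi(W)=b-1$.

Do surgery on a circle in $W$ representing $t$, with the framing for which the
spin structure extends, and call the result $X'$. It is simply connected and has
$b_2(X')=b$. The surjection $H_2(X',Y)\to H_1Y=\Z^b$ is thus an isomorphism, so
the intersection form of $X'$ is trivial. Near each meridian of $L$, the spin
structures on $Y$ induced by $X$ and by $X'$ both agree with that of a small ball
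in $S^3$ containing the meridian. These curves generate $H_1Y$, so the two spin
structures coincide. By Lemma~\ref{lem:unique}, $X'$ is homeomorphic to $X$
relative to $Y$.

The belt sphere of the last surgery is therefore a flat sphere in $X$, and its
complement has fundamental group $G$. Linking number with this sphere is the
homomorphism $\varphi_n$ on $H_1Y$. In other words, its intersection numbers with
the cocores of the handles of $X$ are the coefficients of $\xi+n\zeta$, up to an
overall sign. Suitably oriented, it represents $\xi+n\zeta$. \hfill$\square$

\section{Proof of Theorem~\ref{main}(ii)}\label{sec:no}

Suppose that a flat surface $\Sigma$ of genus $g_1$ represents $\xi+n\zeta$ in
$\widehat X=X\mathbin{\#}g_2(S^2\times S^2)$, where $g_1+g_2\leq g$. We will
extract a solution of the system with $z=\theta^n$.

Let $W$ be the exterior of $\Sigma$. The class of $\Sigma$ has zero intersection
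number with every class. Hence $\partial W=Y\sqcup(\Sigma\times S^1)$, and the
sequence of the pair $(\widehat X,W)$ gives $H_1W=\Z$ and
\[
0\longrightarrow\Z^{2g_1}\longrightarrow H_2W\longrightarrow H_2\widehat X
\longrightarrow0 .
\]
The map $H_1Y\to H_1W$ is $\varphi_n$. We record that $b_2(W)\leq b+2g$, that
$\chi(W)\leq b-1+2g$, and that
\begin{equation}\label{eq:extra}
\text{$H_2W$ is generated by the $T_i$ and at most $1+q+2g$ further classes.}
\end{equation}

We now use the notation of Section~\ref{sec:R}. Let $\Gamma$ be an admissible
quotient of $G=\pi_1W$, and take coefficients in $\K$ or in $\NN\Gamma$. Then the
homology of $W$ has dimension zero in degrees $0$ and $1$. For $\K$ this holds
because $A$ is finite dimensional. For $\NN\Gamma$ it follows from (R3), applied
to the pair consisting of $W$ and a circle that generates $H_1W$. Both components
of $\partial W$ have infinite image in $H_1W$, so $H_0(\partial W)$ and
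$H_1(W,\partial W)$ have dimension zero as well. By duality the same is true of
$H_3W$ and $H_4W$. Thus
\begin{equation}\label{eq:dim}
\dim_\K H_2(W;\K)=\dim^{(2)}H_2(W;\NN\Gamma)=\chi(W)\leq b-1+2g .
\end{equation}

The proof has three steps. We show that the tests die, that the $a_j$, $c_\gamma$
and $c'_\gamma$ survive, and finally that the equations hold.

\begin{lem}\label{lem:die}
The lifted tests, represented by loops in $Q$, are hidden in $G$.
\end{lem}

\begin{proof}
Let $\psi\colon G\to\Gamma$ be an admissible quotient of type $p$. Each copy of
the group of $J$ maps to the nilpotent group $\Gamma'$. A nilpotent quotient of a
knot group is cyclic. So the restriction of $\psi$ to $\pi_1Y$ factors through a
homomorphism $\psi_0$ on $\pi_1Y_0$. In $Y_0$ the lifted tests are freely
homotopic to the $\eta_i$, so we must show that $\psi_0(\eta_i)=1$ for all $i$.

Glue $l$ copies of $M_J\times I$ to $Y_0\times I$ along solid tori in the upper
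boundaries, as the copies of $Z$ were glued in Section~\ref{sec:yes}. This is a
cobordism from $Y_0\sqcup M_J\sqcup\dots\sqcup M_J$ to $Y$. The homomorphism
$\psi_0$ extends over it. On the $i$-th copy of $M_J$ the extension $\psi_i$ has
cyclic image, generated by $\psi_0(\eta_i)$. By the Mayer--Vietoris sequence, the
second homology of the cobordism modulo that of its boundary has dimension at
most $l$, with real or with $\NN\Gamma$ coefficients. So (R1) gives
\[
\Bigl|\rho(Y,\psi)-\rho(Y_0,\psi_0)-\sum_i\rho(M_J,\psi_i)\Bigr|\leq2l .
\]
On the other hand, (R1) and \eqref{eq:dim} give
$|\rho(Y,\psi)+\rho(\Sigma\times S^1,\psi)|\leq2(b+2g)$. By (R2) and the choice
\eqref{eq:d} of $d$, it follows that $\sum_i\rho(M_J,\psi_i)<d$. The order of
$\psi_0(\eta_i)$ is infinite or a power of $p$. So by \eqref{eq:trefoil} each
term of the sum is at least $d$ unless $\psi_0(\eta_i)=1$, in which case it is
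zero. Hence all $\psi_0(\eta_i)$ are trivial.
\end{proof}

For $u\in\pi_*$, let $[u]\in A$ be the image of the class of $u$ under
\[
H_1(M;\Lambda_\R)\xrightarrow{\ \iota\ }H_1(Y;\Lambda_\R)\longrightarrow
H_1(W;\Lambda_\R)=A .
\]
By Lemma~\ref{lem:Y}(i), this is the value of $h$ on any loop in $Q$ that
represents $u$. The map $u\mapsto[u]$ is a homomorphism, and conjugating $u$ by
$t$ or by $s$ multiplies $[u]$ by $t$ or by $t^n$. By Lemmas~\ref{lem:die}
and~\ref{lem:lower}, $[u]=0$ for $u\in\mathcal K$. So $H_1(M_R;\Lambda_\R)\to A$
vanishes on $P_0$ and induces a map
\[
H_1(V;\Lambda_\R)\longrightarrow A .
\]

\begin{lem}\label{lem:survive}
The kernel of this map meets each eigenspace of $t$ in a subspace of dimension at
most $2g$.
\end{lem}

\begin{proof}
Let $P\supset P_0$ be the kernel of $H_1(M_R;\Lambda_\R)\to A$. Suppose that
$u_1,\dots,u_e\in P$ project to independent eigenvectors in $H_1(V;\Lambda_\R)$
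with the same eigenvalue $\omega$. The module $H_1(V;\Lambda_\R)$ is semisimple,
and $\Bl$ identifies $P_0$ with its dual. So there are $u'_1,\dots,u'_e\in P_0$
with $\Bl(u_i,u'_j)=\delta_{ij}/(t-\omega)$ in $\K/\Lambda_\R$.

A cycle in $Q$ representing an element $u\in P$ bounds a chain in $W$ with
coefficients in $\Lambda_\R$, and a chain in $Y$ with coefficients in $\K$. Their
difference is a class $z(u)\in H_2(W;\K)$. To intersect $z(u)$ with $z(u')$, push
one of the two chains in $Y$ into a collar. The chains in $W$ contribute an
element of $\Lambda_\R$, and what remains is a linking number in $Y$. By
Lemma~\ref{lem:Y}(i),
\[
z(u)\cdot z(u')\equiv\pm\Bl(u,u')\pmod{\Lambda_\R},
\]
with a sign that depends only on conventions. The determinant of the matrix
$\bigl(z(u_i)\cdot z(u'_j)\bigr)$ thus has a pole of order $e$ at $\omega$. In
particular it is not zero, and the intersection form on $H_2(W;\K)$ has rank at
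least $e$.

Since $H_3(W,\partial W;\K)\cong H^1(W;\K)=0$, the space $H_2(Y;\K)$ injects into
$H_2(W;\K)$. It lies in the radical of the form. By Lemma~\ref{lem:Y}(ii) and
\eqref{eq:dim}, the rank of the form is at most $(b-1+2g)-(b-1)=2g$.
\end{proof}

It remains to compare the two bounds on $\RR$. Write $u^\pm$ for $[u]^\pm$. The
class $[a_j]$ is annihilated by $t^2-t-1$, so $ta_j^+=\theta a_j^+$. If $c$ is
one of the $c_\gamma,c'_\gamma$, then $[c]$ is annihilated by $t^2+t-1$. So
$c^+=0$ and $tc^-=\theta^{-1}c^-$, and consequently
\[
[u]\wedge[c]=u^+\otimes c^-\qquad\text{for all }u\in\pi_*.
\]
In $H_1(V;\Lambda_\R)$ the components of the $2g+1$ classes $a_j$ form a basis of
the $\theta$-eigenspace, and the components of the $c_\gamma,c'_\gamma$ form a
basis of the $\theta^{-1}$-eigenspace. Lemma~\ref{lem:survive} has two
consequences. First, $a_j^+\neq0$ for some $j$. Second, after discarding at most
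$2g$ cells, the vectors $c_\gamma^-$ and $c_\gamma^{\prime-}$ of the remaining
cells are linearly independent.

The curves of the wedge in $S_i$ form a symplectic basis of $T_i$, and they can
be pushed off into $Q$. So a suitable lift of $T_i$ has area zero if it belongs
to a triple commutator, and it has area
\[
\bar r_\gamma=a_j^+\otimes c_\gamma^-+w_j(\ell_1)^+\otimes c_\gamma^{\prime-}
\]
up to sign if it belongs to $r_\gamma$. By Lemma~\ref{lem:upper} and
\eqref{eq:extra},
\[
\RR=\sum_{\gamma\text{ remaining}}\Lambda\,\bar r_\gamma+\EE ,
\]
where the $\Lambda$-module $\EE$ is generated by $k_0:=1+q+4g$ elements. These
include the $\bar r_\gamma$ of the discarded cells. By Lemmas~\ref{lem:die}
and~\ref{lem:lower}, on the other hand,
\[
\bar v_\gamma:=w_j(\ell_2)^+\otimes c_\gamma^-+w_j(\ell_3)^+\otimes
c_\gamma^{\prime-}\in\RR .
\]

Let $B\subset\LL$ be the direct sum, over the remaining cells, of the spaces
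$(A^+\otimes c_\gamma^-)\oplus(A^+\otimes c_\gamma^{\prime-})$. Each of these is
a copy of $U:=A^+\oplus A^+$, on which the generator of $\Lambda$ acts as
$\theta^{-1}t$. For a remaining cell $\gamma$, both $\bar r_\gamma$ and
$\bar v_\gamma$ lie in the summand of $\gamma$. So $\bar v_\gamma$ lies in the sum
of $\EE\cap B$ and the modules $\Lambda\bar r_{\gamma'}$ of the remaining cells
$\gamma'$.

From now on fix $j$ with $a_j^+\neq0$, and drop it from the notation. Fix also an
equation $\ell_1\cdot\ell_2=\ell_3$. The number $N'$ of remaining cells that
belong to this copy and this equation satisfies $N'\geq N-2g>k_0$. Project $B$
onto the sum $U^{N'}$ of their summands, and let $\EE'$ be the image of
$\EE\cap B$. In each of these summands, $\bar r_\gamma$ and $\bar v_\gamma$ are
the same two vectors
\[
r=\bigl(a^+,\ w(\ell_1)^+\bigr),\qquad v=\bigl(w(\ell_2)^+,\ w(\ell_3)^+\bigr)
\]
of $U$. We obtain
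\begin{equation}\label{eq:key}
(\Lambda v)^{N'}\subset(\Lambda r)^{N'}+\EE' .
\end{equation}
The rational span $\Q\EE'$ is a subquotient of $\Q\EE$. Since $\Lambda_\Q$ is a
principal ideal domain, every subquotient of $\Q\EE'$ is generated over
$\Lambda_\Q$ by $k_0$ elements. We use \eqref{eq:key} twice, first rationally and
then integrally.

Let $D=(\Lambda_\Q v+\Lambda_\Q r)/\Lambda_\Q r$. By \eqref{eq:key}, the direct
sum of $N'$ copies of the cyclic module $D$ is a subquotient of $\Q\EE'$. As
$N'>k_0$, this forces $D=0$. So $v\in\Lambda_\Q r$. The operator $\theta^{-1}t$
fixes $a^+$, so the first coordinate gives $w(\ell_2)^+\in\Q a^+$. For the
equation $0\cdot y_i=0$ the word $w(\ell_2)$ is $x_i$. Hence there are rational
numbers $y_1,\dots,y_k$ with
\[
x_i^+=y_i\,a^+ ,
\]
and it follows that $w(\ell)^+=\ell(\theta^n,y)\,a^+$ for every form $\ell$.

Now return to an arbitrary equation. We have just seen that both coordinates of
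$r$ and of $v$ are real multiples of $a^+$. So $\Lambda$ acts on $r$ and $v$
through $t\mapsto1$, and $\Lambda r=\Z r$. Let $v_\nu\in U^{N'}$ be the vector
with $v$ in the $\nu$-th place and zero elsewhere. By \eqref{eq:key} there are
$\varepsilon_\nu\in\EE'$ with $v_\nu-\varepsilon_\nu\in(\Z r)^{N'}$. These
$\varepsilon_\nu$ are fixed by $t$. The fixed subspace of $\Q\EE'$ is a submodule,
so its dimension over $\Q$ is at most $k_0$. The $\varepsilon_\nu$ therefore
generate a free abelian group of rank at most $k_0$. The image of this group in
$(U/\Z r)^{N'}$ is the direct sum of $N'$ copies of the cyclic group generated by
$v$. As $N'>k_0$, that cyclic group is trivial. So $v=\kappa r$ for an integer
$\kappa$, and since $a^+\neq0$ this means that
\[
\ell_2(y)=\kappa\in\Z\qquad\text{and}\qquad
\ell_3(\theta^n,y)=\kappa\,\ell_1(\theta^n,y).
\]
Applied to the equations $0\cdot y_i=0$, the first statement shows that
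$y\in\Z^k$. The two together show that $(\theta^n,y)$ satisfies every equation of
the system. By Lemma~\ref{lem:system}, $n\in E$. \hfill$\square$

\end{document}
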